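# R-equivalence and the Kneser–Tits problem for exceptional groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every group of type $F_4$, over any field, is $R$-trivial. We construct groups of types $E_6$, $E_7$ and $E_8$, both simply connected and adjoint, that are not $R$-trivial and hence not stably rational. We also determine the exceptional Tits indices for which the Kneser–Tits conjecture holds over all fields. It fails exactly for $E_{7,1}^{66}$, $E_{8,1}^{91}$ and $E_{8,1}^{133}$.

## 1. Introduction

Let $G$ be a connected linear algebraic group over a field $K$. The points of $G(K)$ that can be joined to $1$ by a $K$-rational map $\mathbb P^1\dashrightarrow G$ form a normal subgroup $RG(K)$, with quotient $G(K)/R$. The group $G$ is *$R$-trivial* if $G(F)/R=1$ for all field extensions $F/K$. Stably rational groups are $R$-trivial.

Suppose that $G$ is simply connected, absolutely almost simple and isotropic. Let $G(K)^+$ be the subgroup generated by the $K$-points of the unipotent radicals of the parabolic $K$-subgroups. The Kneser–Tits problem asks whether $W(K,G)=G(K)/G(K)^+$ is trivial. Platonov [Pl] found counterexamples in type $A$. Gille [G3, Thm. 7.2] proved that $W(K,G)\cong G(K)/R$.

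**Previous results.** Groups of type $G_2$ are rational. Groups of type $F_4$ are the automorphism groups of Albert algebras. Alsaody–Chernousov–Pianzola [ACP1] and Thakur [T1] proved that they are $R$-trivial for first Tits constructions. Thakur [T2] proved this for some isotope of every Albert algebra. The structure group of every Albert algebra is $R$-trivial [ACP2, T3].

The equality $W(K,G)=1$ is known over all fields for many exceptional indices, including the following.

* Quasi-split groups, isotropic groups of types ${}^{3,6}D_4$ and ${}^1E_6$, and the index $E_{8,4}^{28}$. See [CP], [Pr], [G3, Thm. 6.1] and [GS].
* The index ${}^2E_{6,1}^{29}$ [Ga].
* The index $E_{8,2}^{66}$ [PTW].
* The indices $E_{7,1}^{78}$ and $E_{8,2}^{78}$ [ACP2, T3].

It holds for all indices over global fields [G3]. Česnavičius [Če] recently proved it over fields of cohomological dimension at most $2$, where the last case was $E_{7,1}^{66}$. To my knowledge, no exceptional counterexample was known, and no group of type $E_6$, $E_7$ or $E_8$ was known not to be $R$-trivial.

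**New results.**

**Theorem A.** *Every group of type $F_4$ over any field is $R$-trivial.*

**Theorem B.** *Each of the groups $E_6^{sc}$, $E_6^{ad}$, $E_7^{sc}$, $E_7^{ad}$, $E_8$ has an anisotropic form $G$ over a field $K=\mathbb C(t_1,\dots,t_n)$ with $G(K)/R\neq1$.*

**Theorem C.** *Fix an isotropic Tits index of type ${}^{3,6}D_4$, $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$.*

1. *If it is $E_{7,1}^{66}$, $E_{8,1}^{91}$ or $E_{8,1}^{133}$, there is a simply connected group $G$ of that index over a field $K=\mathbb C(t_1,\dots,t_n)$ with $W(K,G)\ne1$.*
2. *Otherwise $W(K,G)=1$ for every field $K$ and every simply connected $K$-group $G$ of that index.*

In particular, the group of rational points of an isotropic group of type $E_8$ need not be simple. The new content of Theorem C is part 1. Part 2 combines Theorem A and the results listed above with two short arguments in §7. We do not decide whether groups of type $F_4$ are stably rational.

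**Sources of the methods.** Our use of torsors on the affine line in §3 follows Gille's proof of the norm principle [G1]. The obstruction in §4 extends Platonov's valuation-theoretic approach to $SK_1$ to arbitrary semisimple groups. Finite abelian subgroups like those in §5 are familiar from work on essential dimension [RY, CS] and on gradings of Lie algebras. The use of triquadratic extensions in §6 goes back to [STW] and [G2].

## 2. Standard tools

Let $G$ be a semisimple group over a field $k$ of positive characteristic. It lifts to a complete discrete valuation ring with residue field $k$ and fraction field $K$ of characteristic $0$. The generic fibre has the same Tits index, and specialization gives $G(K)/R\cong G(k)/R$ ([Če, Thm. 2.4]; see also [GS]). It therefore suffices to prove our theorems in characteristic $0$. **From now on all fields have characteristic $0$.**

We use three known results.

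**(T1) Birational invariance** [CTS, Prop. 11]. If two connected linear $K$-groups are stably birational, their sets of $R$-equivalence classes are in bijection.

For example, let $M$ be a Levi subgroup of a parabolic $K$-subgroup of a reductive group $G$, and let $Z$ be a split central torus of $M$. Then $G$, $M$ and $M/Z$ are stably birational, by the big cell and Hilbert's Theorem 90.

**(T2) The norm principle** [G1, M1]. Let $1\to M'\to M\xrightarrow{\mu}S\to1$ be exact, with $M'$ semisimple simply connected and $S$ a quasi-trivial torus. For every finite extension $F/K$,
$$N_{F/K}\big(\mu(RM(F))\big)\subset\mu(RM(K)).$$

If $M'_F$ is quasi-split, it follows that $N_{F/K}(S(F))\subset\mu(RM(K))$. Indeed, $M_F$ then has a maximal torus that is an extension of $S_F$ by a quasi-trivial torus. By Hilbert 90 this torus is rational, and its $F$-points map onto $S(F)$.

**(T3) Torsors on the line** [RR]. Every torsor over $\mathbb A^1_K$ under a connected reductive $K$-group is pulled back from $K$.

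We also need the following observation.

**Lemma 2.1.** *Let $1\to M'\to M\xrightarrow{\mu}S\to1$ be an exact sequence of connected linear $K$-groups. Let $Y$ be a rational $K$-variety, and let $f:Y\to S$ be smooth and surjective with geometrically integral fibres. Suppose that, for every field $F/K$, we have $\mu(M(F))=f(Y(F))$ and the fibres of $f$ over points of this set are stably $F$-rational. Then $M$ and $M'$ are stably birational.*

*Proof.* The variety $M\times_SY$ is an $M'$-torsor over $Y$. Taking $F=K(Y)$ shows that this torsor is generically trivial, so $M\times_SY$ is birational to $M'\times Y$. Taking $F=K(M)$ shows that the generic fibre of $M\times_SY\to M$ is stably rational. ∎

## 3. Groups of type $F_4$

Let $J$ be an Albert algebra over $K$ with cubic norm $N$. Let $G=\mathbf{Str}(J)$ be the group of similarities of $N$. It is connected reductive of dimension $79$, and the stabilizer of $1\in J$ is $\mathbf{Aut}(J)$. The lines spanned by elements of rank one form a projective homogeneous $G$-variety $\mathcal P$ of dimension $16$.

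We use the following standard facts; see [KMRT, §§37–40], [SV, Chs. 5 and 7] and [PR].

* $J$ is reduced if and only if $N$ is isotropic. In that case $N$ is similar to the norm of the hermitian matrix algebra $H_3(C)$ for an octonion algebra $C$. This *coordinate algebra* is determined by the similarity class of $N$.
* For any $J$ there is an octonion $K$-algebra $C$ such that $C_F$ is the coordinate algebra of $J_F$ whenever $J_F$ is reduced. We write $n$ for its norm.
* If $e$ is a primitive idempotent, the quadratic form $q_e(x)=N(e+x)$ on the $10$-dimensional Peirce space $J_0(e)$ is similar to $\langle1,-1\rangle\perp n$.
* If $L\subset J$ is a cubic étale subalgebra, its pointwise stabilizer $D=\mathbf{Aut}(J/L)$ is simply connected of type $D_4$. If $L=Ke\times\Delta$, then $D$ is the spin group of the orthogonal complement of $\Delta$ in $(J_0(e),q_e)$.

Fix such an $L$. We shall show that $D$ is stably birational to $G$.

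### 3.1. The variety of frames

Put $\overline X=R_{L/K}(\mathcal P_L)$. Its geometric points are triples $([v_1],[v_2],[v_3])$ of points of $\mathcal P$. Since the $v_i$ have rank one,
$$N(a_1v_1+a_2v_2+a_3v_3)=a_1a_2a_3\,N(v_1+v_2+v_3).\tag{1}$$
Let $X\subset\overline X$ be the open set where $N(v_1+v_2+v_3)\neq0$. The primitive idempotents $e_1,e_2,e_3$ of $L\otimes\overline K$ define a point $x_0\in X(K)$.

The group $G(\overline K)$ is transitive on $X(\overline K)$. Indeed, we can move $v_1+v_2+v_3$ to $1$. By (1), each $v_i$ then has trace $1$, so the $v_i$ are primitive idempotents with sum $1$. Such triples are conjugate under $\mathbf{Aut}(J)(\overline K)$.

Thus $X=G/M$, where $M$ is the stabilizer of $x_0$. An element $g\in M$ acts on $L$ as multiplication by $\mu(g):=g(1)$. For invertible $l\in L$, the Jordan operator $U_l$ lies in $M$, and $\mu(U_l)=l^2$. We obtain an exact sequence
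$$1\to D\to M\xrightarrow{\ \mu\ }R_{L/K}\mathbb G_m\to1.\tag{2}$$
In particular $M$ is connected reductive. Over $\overline K$ it is generated by $D$ and the $U_l$, so it preserves the six Peirce spaces of $(e_1,e_2,e_3)$.

Over each field factor $L_i$ of $L$, the variety $\mathcal P$ has a point, hence an open cell isomorphic to $\mathbb A^{16}$. Since $G(L_i)$ is Zariski dense, some translate of this cell contains any two given $L_i$-points. Consequently $X$ is rational, and any two points of $\overline X(K)$ lie in an open subset isomorphic to $\mathbb A^{48}_K$.

**Proposition 3.1.** *$G(K)$ acts transitively on $X(K)$.*

*Proof. Step 1: $J$ is reduced.* The group $G$ and the varieties $\mathcal P$ and $X$ depend only on the similarity class of $N$ and on the abstract algebra $L$. So we may take $J=H_3(C)$. The group $\mathbf{GL}_3$ acts by the similarities $x\mapsto gxg^t$, and this action commutes with the entrywise action of $\mathbf{Aut}(C)$.

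Consider the point of $\mathcal P^4$ given by the three diagonal idempotents and the matrix $u$ all of whose entries are $1$. An element of its stabilizer preserves the Peirce spaces. After scaling, it fixes $u$, hence each Peirce component of $u$, hence all of $H_3(K)$. The stabilizer is therefore $\mathbb G_m\times\mathbf{Aut}(C)$. Since $79-15=4\cdot16$, the orbit is open.

It follows that $\overline X\times\mathcal P$ has a unique open orbit $\Omega$, which is defined over $K$ and maps onto $X$. The fibres of $\Omega\to X$ are nonempty open subsets of the rational variety $\mathcal P$. Hence $\Omega(K)\to X(K)$ is surjective, and it suffices to prove transitivity on $\Omega(K)$.

Identify the vector spaces $K^3$ and $L$. Apply $v\mapsto[vv^t]$ to the three primitive idempotents of $L\otimes\overline K$ and to their sum. This gives a $K$-point $z_0$ of $\overline X\times\mathcal P$. It is $\mathbf{GL}_3(\overline K)$-conjugate to the point considered above, so it lies in $\Omega$ and has stabilizer $\mathbb G_m\times\mathbf{Aut}(C)$. The $G(K)$-orbits on $\Omega(K)$ therefore correspond to the kernel of
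$$H^1(K,\mathbf{Aut}(C))\to H^1(K,G).$$
An element of this kernel is an octonion algebra $C'$ such that $H_3(C')$ and $H_3(C)$ have similar norms. Then $C'\cong C$, so the kernel is trivial.

*Step 2: if $\overline X\smallsetminus X$ has a point over a field $F$, then $J_F$ is reduced.* Represent the point by $v\in J_F\otimes_FL_F$. By (1), all the elements $(\mathrm{id}\otimes\mathrm{Tr}_{L_F/F})(lv)\in J_F$, with $l\in L_F$, have norm $0$. They are not all zero, because the trace form of $L_F$ is nondegenerate.

*Step 3: the general case.* Let $x_1\in X(K)$. Choose a morphism $x:\mathbb A^1_K\to\overline X$ with $x(0)=x_0$ and $x(1)=x_1$. Pull back the $M$-torsor $G\to X$ to a torsor $\mathcal T$ over $U=x^{-1}(X)$.

Let $p$ be a closed point outside $U$. By Step 2, $J$ is reduced over $K(p)$. It is therefore reduced over the completion $K(p)((\pi))$ of the function field at $p$. By Step 1, $\mathcal T$ is trivial over this completion.

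We can thus glue in trivial torsors over the completed local rings at the finitely many missing points, and extend $\mathcal T$ to $\mathbb A^1_K$. By (T3), its fibres at $0$ and $1$ are isomorphic. The fibre at $0$ is trivial, so $x_1\in G(K)x_0$. ∎

Proposition 3.1 is the weak Skolem–Noether property for *isotopic* embeddings. For Albert algebras in characteristic $0$, it answers a question of Garibaldi and Petersson [GP, (4.1.3)], which was also left open in [ACP2].

### 3.2. The multipliers

**Proposition 3.2.** $\mu(M(K))=K^\times\cdot n\big((C\otimes L)^\times\big)$.

*Proof.* Write $L=\prod L_i$ as a product of fields. Let $g\in M(K)$, and put $\lambda=\mu(g)=(\lambda_i)$. Then $g$ multiplies $N$ by $N_{L/K}(\lambda)$.

Over $F=L_i$ we have $L\otimes F=Fe\times\Delta$ with $ge=\lambda_ie$. The map $g$ preserves $J_0(e)$ and multiplies $q_e$ by $N_{L/K}(\lambda)/\lambda_i$. By Witt cancellation, this scalar is a similarity factor of the Pfister form $n_F$, hence a value of $n_F$. This proves the inclusion $\subset$.

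Conversely, homotheties and the operators $U_l$ show that $\mu(M(K))$ contains $K^\times L^{\times2}$. Let $F/L_i$ be a finite extension that splits $C$, and again write $L\otimes F=Fe\times\Delta$. The form $q_e$ is hyperbolic, so the complement of $\Delta$ has Witt index at least $3$. Thus $D_F$ is quasi-split.

Apply (T2) to $(a,1)\in F^\times\times\Delta^\times$. It shows that $\mu(M(K))$ contains the element with component $N_{F/L_i}(a)$ in $L_i$ and $1$ in the other factors. Finally, every nonzero value of $n$ over $L_i$ is a square or a norm of this kind. If $C_{L_i}$ is split, take $F=L_i$. Otherwise every nonscalar element of $C_{L_i}$ generates a quadratic field that splits $C$. ∎

**Theorem 3.3.** *The group $D=\mathbf{Aut}(J/L)$ is stably birational to $\mathbf{Str}(J)$. In particular it is $R$-trivial.*

*Proof.* By Proposition 3.1 over $K(X)$, the torsor $G\to X$ is generically trivial. Since $X$ is rational, $G$ and $M$ are stably birational.

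We now apply Lemma 2.1 to (2), with
$$Y=\mathbb G_m\times R_{L/K}(C_L^\times),\qquad f(c,z)=c\,n(z).$$
Here $C^\times$ denotes the variety of invertible octonions. Proposition 3.2, applied over $F$, gives $\mu(M(F))=f(Y(F))$ for all $F$. By multiplicativity of $n$, a fibre of $f$ that has an $F$-point is isomorphic over $F$ to the geometrically integral variety
$$Y_1=\{z\in R_{L/K}(C_L^\times): n(z)\in\mathbb G_m\}.$$

To see that $Y_1$ is stably rational, put
$$Y_2=\{(z,y)\in Y_1\times C^\times:n(z)=n(y)\}.$$
The substitution $z=yw$ identifies $Y_2$ with $C^\times\times R_{L/K}(\{n(w)=1\})$, which is rational. The generic fibre of $Y_2\to Y_1$ is a quadric $n(y)=c$. It has the point $z$ over a cubic étale extension of $K(Y_1)$. By Springer's theorem on extensions of odd degree, it has a point over $K(Y_1)$, so it is rational.

Thus $Y_1$ is stably rational, and $M$ and $D$ are stably birational. The last assertion follows from (T1) and the $R$-triviality of $\mathbf{Str}(J)$ [ACP2, T3]. ∎

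**Proof of Theorem A.** Let $H=\mathbf{Aut}(J)$. A regular semisimple element $h\in H(K)$ lies in a maximal $K$-torus. The fixed algebra of that torus is a cubic étale subalgebra $L\subset J$, as one checks over $\overline K$. So $h\in\mathbf{Aut}(J/L)(K)$, and $h\in RH(K)$ by Theorem 3.3.

Since $H(K)$ is Zariski dense, each of its elements is a product of two regular semisimple elements of $H(K)$. Hence $H(K)/R=1$. The same argument applies over every extension of $K$. ∎

## 4. An obstruction to $R$-equivalence

### 4.1. Monomial valuations

Let $\kappa$ be a field. A weight $\omega\in\mathbb R^n$ defines a valuation $v_\omega$ on $\kappa(s_1,\dots,s_n)$ by
$$v_\omega\Big(\sum c_ms^m\Big)=\min\{\langle\omega,m\rangle:c_m\ne0\}.$$
Its residue field is generated by the monomials $s^m$ with $m\in\Lambda_\omega=\omega^\perp\cap\mathbb Z^n$.

Call $\omega$ *generic* if $\Lambda_\omega=0$. The residue field is then $\kappa$. Call $\omega$ *subgeneric* if $\Lambda_\omega=\mathbb Zm$ has rank one. The vector $m$ is then primitive, and the residue field is $\kappa(y)$ with $y=s^m$.

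**Lemma 4.1.** *Let $Z$ be an affine $\kappa$-variety. Suppose that $g\in Z(\kappa(s_1,\dots,s_n))$ is $v_\omega$-integral for every generic $\omega$. Then $g$ is integral for every $\omega$; write $g_\omega$ for its reduction. Any two reductions at generic weights are linked by a finite chain of such reductions, in which consecutive terms are the values at $y=0$ and $y=\infty$ of some $g_\eta\in Z(\kappa(y))$ with $\eta$ subgeneric.*

*Proof.* The valuation of a nonzero rational function is continuous in $\omega$, and generic weights are dense. This proves the first assertion.

Write the coordinates of $g$ as $p_j/q$ with polynomials $p_j,q$. Consider the finitely many hyperplanes $(m-m')^\perp$, where $m\ne m'$ are exponents occurring in these polynomials. On each chamber of this arrangement the order of the relevant monomials is constant. So $g_\omega$ is the same for all generic $\omega$ in a chamber.

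Given two adjacent chambers, choose a subgeneric $\eta$ in the interior of their common wall. For generic $\omega$ close to $\eta$, the $\omega$-leading term of $p_j$ or $q$ is found in two steps. First take the part of least $\eta$-weight. Then take the term of lowest or highest degree in $y$, according to the side of the wall. Since $g$ is integral on both sides, $g_\eta$ is regular at $0$ and $\infty$, and its values there are the reductions attached to the two chambers.

Any two chambers are linked by a sequence of adjacent chambers, which completes the proof. ∎

### 4.2. Twisting by a finite abelian group

Let $A=\prod_{i=1}^n\mathbb Z/m_i$. Let its $i$-th generator act on $E=\mathbb C(s_1,\dots,s_n)$ by multiplying $s_i$ by a primitive $m_i$-th root of unity. Then $E$ is Galois, with group $A$, over $K=\mathbb C(t_1,\dots,t_n)$, where $t_i=s_i^{m_i}$.

Suppose that $A$ acts, not necessarily faithfully, on a complex linear algebraic group $G$. Galois descent gives a $K$-form ${}^AG$ with
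$${}^AG(F)=G(E\otimes_KF)^A,$$
where $A$ acts on both $G$ and $E$. In particular the fixed group $G^A\subset G(\mathbb C)$ is a subgroup of ${}^AG(K)$.

**Theorem 4.2.** *Suppose that $G$ is semisimple and that its Lie algebra satisfies $\mathfrak g^A=0$. Then ${}^AG$ is anisotropic. If $c\in G^A$ is $R$-equivalent to $1$ in ${}^AG(K)$, then $c$ lies in the subgroup generated by the groups*
$$G^A\cap(G^B)^\circ,\qquad B\subset A\ \text{ with }A/B\text{ cyclic}.$$

*Proof.* Let $s_0$ be a further variable, fixed by $A$. Let $g\in G(E(s_0))^A$, and let $\omega\in\mathbb R^{n+1}$ be generic.

*We claim that $g$ is $v_\omega$-integral.* The morphism $\mathrm{Ad}:G\to\mathrm{End}(\mathfrak g)$ is finite, and valuation rings are integrally closed. So it suffices to show that $\mathrm{Ad}(g)$ is integral.

Suppose it is not. Then there is a monomial $u$ with $v_\omega(u)>0$ such that $u\,\mathrm{Ad}(g)$ is integral and has nonzero reduction $\varphi\in\mathrm{End}(\mathfrak g)$. The group $A$ fixes $g$, scales $u$, and acts trivially on the residue field $\mathbb C$. Hence $a\varphi a^{-1}$ is a scalar multiple of $\varphi$ for each $a\in A$, and $\varphi(\mathfrak g)$ is $A$-stable.

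For $x\in\mathfrak g$, the operator $\mathrm{ad}(u\,\mathrm{Ad}(g)x)$ is conjugate to $u\,\mathrm{ad}(x)$. Reducing its characteristic polynomial shows that $\varphi(x)$ is nilpotent. Since $A$ is abelian, $\varphi(\mathfrak g)$ therefore contains a nonzero nilpotent element $e$ that is an eigenvector for $A$.

By the Jacobson–Morozov theorem there is $h$ with $[h,e]=2e$. The average of $h$ over $A$ satisfies the same equation, so it is a nonzero element of $\mathfrak g^A$. This contradiction proves the claim.

In particular, for every $g\in{}^AG(K)$ the eigenvalues of $\mathrm{Ad}(g)$ are $v_\omega$-integral. So ${}^AG$ contains no nontrivial split torus.

Now suppose that $c$ is $R$-equivalent to $1$. Choose $g\in G(E(s_0))^A$ with value $1$ at $s_0=0$ and value $c$ at $s_0=\infty$. For generic $\omega$ we have $g_\omega\in G^A$. With $\omega_1,\dots,\omega_n$ fixed, $g_\omega=1$ for $\omega_0\gg0$ and $g_\omega=c$ for $\omega_0\ll0$.

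Let $\eta$ be subgeneric, with residue field $\mathbb C(y)$. The group $A$ scales $y$ by a character; let $B$ be its kernel. Then $A/B$ is cyclic and $g_\eta\in G^B(\mathbb C(y))$. So the values of $g_\eta$ at $0$ and $\infty$ lie in the same connected component of $G^B$. Lemma 4.1 now gives the result. ∎

## 5. Groups that are not $R$-trivial

In a simply laced root system we give roots squared length $2$ and identify them with coroots. We write $Q\subset P$ for the root and weight lattices.

The least squared length of a nonzero vector of $P$ is $2$ for $E_8$, $3/2$ for $E_7$, and $1$ for $D_4$ and $D_6$. For $D_6$, in standard coordinates, the only vectors of $P$ of squared length $1$ are the $\pm\epsilon_i$. The *half-spin lattice* $Q+\mathbb Z(\frac12,\dots,\frac12)$ of $D_6$ has minimum $3/2$.

**Lemma 5.1.** *Let $\Phi$ be irreducible and simply laced. Let $Q\subset Y\subset P$ be a lattice whose nonzero vectors have squared length greater than $1$. If an isometry $w$ satisfies $(w-1)Q\subset2Y$, then $w=\pm1$.*

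*Proof.* For a root $\alpha$, the vectors $(w\alpha\pm\alpha)/2$ lie in $Y$, and their squared lengths add up to $2$. So one of them is zero, and $w\alpha=\pm\alpha$. The signs agree for nonorthogonal roots, hence for all roots. ∎

### 5.1. Types $D_6$, $E_7$ and $E_8$

Let $\widetilde G$ be the simply connected complex group of one of these types, with maximal torus $\widetilde T$. Let $\nu$ be an element of the normalizer of $\widetilde T$ that represents $-1$ in the Weyl group.

The element $\nu$ centralizes $A_0=\widetilde T[2]$. It both fixes and inverts $\nu^2\in\widetilde T$, so $\nu^2\in A_0$. Thus $A=\langle A_0,\nu\rangle$ is a finite abelian group. It acts by conjugation on every central quotient of $\widetilde G$.

**Proposition 5.2.** *Let $G$ be $E_8$, $E_7^{sc}$, $E_7^{ad}$, or the group of type $D_6$ whose cocharacter lattice is the half-spin lattice. Then ${}^AG$ is anisotropic and ${}^AG(K)/R\neq1$.*

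*Proof.* Let $T\subset G$ be the image of $\widetilde T$, and let $Y$ be its cocharacter lattice. The character group of $A_0$ is $P/2P$, and no root lies in $2P$. Hence $\mathfrak g^{A_0}=\mathrm{Lie}(T)$. Since $\nu$ inverts $T$, we get $\mathfrak g^A=0$.

An element of $G^A$ normalizes $(G^{A_0})^\circ=T$ and centralizes the image of $A_0$. Its class $w$ in the Weyl group therefore satisfies $(w-1)Q\subset2Y$. By Lemma 5.1 we obtain a homomorphism $\varepsilon:G^A\to\{\pm1\}$. It sends the image of $\nu$ to $-1$. By Theorem 4.2, it suffices to show that $\varepsilon$ is trivial on $G^A\cap(G^B)^\circ$ whenever $A/B$ is cyclic.

The group $B_0=B\cap A_0$ has index at most $2$ in $A_0$. The reductive group $(G^{B_0})^\circ$ contains $(G^B)^\circ$ and has maximal torus $T$. Its root system $\Phi_0$ consists of the roots trivial on $B_0$, and these are all congruent modulo $2P$.

If $\alpha,\beta\in\Phi_0$ are not proportional, then $(\alpha\pm\beta)/2$ are nonzero vectors of $P$ whose squared lengths add up to $2$. This is impossible for $E_7$ and $E_8$. For $D_6$ it forces $\alpha$ and $\beta$ to involve the same two coordinates. So $\Phi_0$ has rank at most $2$, and no element of its Weyl group inverts $T$. ∎

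### 5.2. Type $E_6$

Let $G$ be simply connected or adjoint of type $E_6$ over $\mathbb C$. Fix a pinning with maximal torus $T$ and diagram involution $\sigma_0$. We use Bourbaki's numbering, so $\sigma_0$ exchanges $\alpha_1$ and $\alpha_6$.

The group $G^{\sigma_0}$ has type $F_4$ and maximal torus $S=T^{\sigma_0}$. The $24$ roots fixed by $\sigma_0$ form a system of type $D_4$, and $\sigma_0$ is the identity on their root spaces. The cocharacter and character lattices of $S$ are $Q(D_4)$ and $P(D_4)$. The other $48$ roots restrict two-to-one onto the $24$ vectors of squared length $1$ in $P(D_4)$.

Choose $\nu\in G^{\sigma_0}$ inverting $S$. It acts on $T$ as the longest Weyl element, which is $-\sigma_0$. Put
$$t=(\alpha_1^\vee+\alpha_6^\vee)(\sqrt{-1})\in S,\qquad z=t^2,\qquad \sigma=\mathrm{Int}(t)\,\sigma_0,\qquad c=\nu\,\alpha_1^\vee(-1).$$
Then $z\ne1$. Every $\sigma_0$-fixed root $\beta$ satisfies $\beta(z)=(-1)^{2\langle\beta,\alpha_1\rangle}=1$. Moreover
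$$\sigma(c)=\nu\,t^{-2}\alpha_6^\vee(-1)=c,\qquad \sigma^2=\mathrm{Int}(z),\qquad c^2=\nu^2z\in S[2].$$
Identify $A_0=S[2]$ with its image in $\mathrm{Aut}(G)$. Both $\sigma$ and $\mathrm{Int}(c)$ centralize it. So $A=\langle A_0,\sigma,\mathrm{Int}(c)\rangle$ is a finite abelian group, and $c\in G^A$.

**Proposition 5.3.** *${}^AG$ is anisotropic, and $c$ is nontrivial in ${}^AG(K)/R$.*

*Proof.* No root is trivial on $A_0$, and $\sigma\,\mathrm{Int}(c)$ inverts $T$. So $\mathfrak g^A=0$. An element of $G^A$ normalizes $T$ and $S=T^\sigma$, and centralizes $S[2]$. By Lemma 5.1 with $Y=Q(D_4)$, it acts on $S$ by a sign. This defines $\varepsilon:G^A\to\{\pm1\}$ with $\varepsilon(c)=-1$.

Suppose that $A/B$ is cyclic and that some $x\in G^A\cap(G^B)^\circ$ inverts $S$. By Theorem 4.2 it suffices to derive a contradiction.

Let $B_0=B\cap A_0$, and let $\Phi_0$ be the set of roots trivial on $B_0$. Since $x\in(G^{B_0})^\circ$, the rank of $\Phi_0$ is at least $4$. In particular $B_0$ has index exactly $2$ in $A_0$.

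The restrictions to $S$ of the roots in $\Phi_0$ are congruent modulo $2P(D_4)$. By the length argument used above, two nonproportional congruent restrictions must both have squared length $2$. The roots over a single pair of opposite short vectors span rank at most $2$. Hence, after renumbering the coordinates of $D_4$,
$$\Phi_0=\{\pm\epsilon_1\pm\epsilon_2,\ \pm\epsilon_3\pm\epsilon_4\}.$$

These roots are trivial on $z$, so $z\in B_0$. The image of $\sigma$ in the cyclic group $A/B$ thus has order at most $2$, and so it lies in the image of $A_0$. Choose $a\in A_0$ with $\sigma a\in B$.

Then $x$ lies in the identity component of the fixed group of $\sigma a$ in $(G^{B_0})^\circ$. This component is reductive with maximal torus $S$. Its roots are those $\beta\in\Phi_0$ with $\beta(ta)=1$. Since $x$ inverts $S$, all of $\Phi_0$ must occur.

For $\beta,\beta'\in\Phi_0$, the character $(\beta-\beta')/2$ of $S$ is therefore trivial on $(ta)^2=z$. These characters include all the $\epsilon_i$ and $\frac12(\epsilon_1+\dots+\epsilon_4)$, so they generate $P(D_4)$. Hence $z=1$, a contradiction. ∎

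Propositions 5.2 and 5.3 prove **Theorem B**.

### 5.3. The indices $E_{7,1}^{66}$ and $E_{8,1}^{133}$

Let $\mathcal G$ be the simply connected complex group of type $E_7$, respectively $E_8$. Let $M$ be the standard Levi subgroup obtained by deleting $\alpha_1$, respectively $\alpha_8$. Its derived group $\widetilde G$ is simply connected of type $D_6$, respectively $E_7$. Its connected centre $Z$ is isomorphic to $\mathbb G_m$.

The cocharacter lattice of $G=M/Z$ is the orthogonal projection of the coroot lattice of $\mathcal G$ to the span of the roots of $M$. The deleted root projects to minus the fundamental weight of its neighbour in the Dynkin diagram. So this lattice is a half-spin lattice of $D_6$, respectively $P(E_7)$. In both cases Proposition 5.2 applies to $G$.

Twist $\mathcal G$ by the subgroup $A\subset\widetilde G$ of §5.1. Since $A$ centralizes $Z$, the group ${}^A\mathcal G$ contains the split torus $Z_K$. Its centralizer is ${}^AM$, and ${}^AM/Z_K={}^AG$ is anisotropic. Hence ${}^A\mathcal G$ has index $E_{7,1}^{66}$, respectively $E_{8,1}^{133}$. By (T1) and Proposition 5.2,
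$$W(K,{}^A\mathcal G)\cong{}^A\mathcal G(K)/R\neq1.$$

## 6. The index $E_{8,1}^{91}$

Put $k=\mathbb C(\lambda,u_1,u_2,u_3)$, $a_i=u_i^2-4\lambda$ and $k'=k(\sqrt{a_1},\sqrt{a_2},\sqrt{a_3})$. Let $\mathcal N=k^{\times2}N_{k'/k}(k'^\times)$. Extensions with the following property were first found in [STW]. We give a direct proof for this one.

**Lemma 6.1.** *We have $[k':k]=8$. The element $\lambda$ is a norm from each $k(\sqrt{a_i})$, but $\lambda\notin\mathcal N$.*

*Proof.* Let $\Gamma=(\mathbb Z/2)^3$ act on $\mathbb C(s,y_1,y_2,y_3)$ by changing the signs of the $y_i$. It commutes with the involution $\iota:s\mapsto-s,\ y_i\mapsto y_i^{-1}$. Put
$$\lambda=s^2,\qquad x_i=s\,\frac{1+y_i}{1-y_i},\qquad u_i=x_i+\lambda/x_i.$$
The fixed field of $\iota$ is $\mathbb C(\lambda,x_1,x_2,x_3)=k'$. The $i$-th generator of $\Gamma$ sends $x_i$ to $\lambda/x_i$. So $\mathrm{Gal}(k'/k)=\Gamma$, and $\lambda$ is the norm of $x_i\in k(\sqrt{a_i})$.

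Suppose that $\lambda=b^2N_{k'/k}(f)$ with $b\in k^\times$ and $f\in k'^\times$. Put $\varphi=s/(bf^4)$. Then
$$\iota\varphi=-\varphi,\qquad\varphi^2=\prod_{\gamma\in\Gamma}\gamma f/f.$$
Consider the monomial valuations $v_\omega$ in $y_1,y_2,y_3$ over $\kappa=\mathbb C(s)$. They are $\Gamma$-invariant, so $\varphi$ is a unit for each of them.

For a given $\omega$, write $f$ as a monomial times a unit with residue $h$. The monomial contributes $1$ to the product above, so $\varphi_\omega^2=\prod_\gamma\gamma h/h$. For generic $\omega$ this gives $\varphi_\omega=\pm1$.

For subgeneric $\omega$, the monomial $y$ has primitive exponent, so exactly four elements of $\Gamma$ change its sign. Hence
$$\varphi_\omega=\pm\big(h(-y)/h(y)\big)^2.$$
This function takes the same value at $0$ and $\infty$. By Lemma 4.1, the sign $\varphi_\omega$ is the same for all generic $\omega$. But $\iota$ exchanges $v_\omega$ and $v_{-\omega}$, so $\varphi_{-\omega}=-\varphi_\omega$. This is a contradiction. ∎

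Let $K=k(t_1,t_2,t_3)$. For $v\in\mathbb F_2^3$ put $t^v=\prod t_i^{v_i}$ and $a^v=\prod a_i^{v_i}$, with exponents $0$ or $1$. Consider the $14$-dimensional form
$$q=\mathop{\perp}_{v\ne0}\ t^v\langle1,a^v\rangle .$$
Recall that $-1$ is a square in $K$. The form $q$ has three properties.

* It is Witt equivalent to $\langle\!\langle t_1,t_2,t_3\rangle\!\rangle\perp\langle\!\langle a_1t_1,a_2t_2,a_3t_3\rangle\!\rangle$, so it lies in $I^3K$.
* It is anisotropic over $\widehat K=k((t_1))((t_2))((t_3))$, because its residue forms are anisotropic.
* It has a proper similitude with multiplier $\lambda$, because every quaternion algebra $(\lambda,a^v)$ is split.

**Proposition 6.2.** $\mathbf{PGO}^+(q)(K)/R\ne1$.

*Proof.* We show that such a similitude is not $R$-equivalent to $1$, even over $\widehat K$. By Merkurjev's theorem [M2, Thm. 1], the multiplier of a proper projective similitude that is $R$-equivalent to $1$ is a square times a product of norms from finite extensions over which $q$ is hyperbolic.

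Let $\rho:\widehat K^\times\to k^\times$ be the leading coefficient homomorphism. By Lemma 6.1, it suffices to prove that
$$\rho\big(N_{F/\widehat K}(F^\times)\big)\subset\mathcal N\tag{3}$$
for every finite extension $F/\widehat K$ with $q_F$ hyperbolic.

Extend the henselian valuation of $\widehat K$, whose value group is $\mathbb Z^3$, to $F$. Let $\ell$ be the residue field and $\Gamma_F$ the value group. Then $F$ contains $F_0=\ell((t_1))((t_2))((t_3))$, and taking leading coefficients turns $N_{F_0/\widehat K}$ into $N_{\ell/k}$. All residue forms of $q_F$ are hyperbolic.

Let $V$ be the kernel of $\mathbb F_2^3\to\Gamma_F/2\Gamma_F$. For each nonzero $v\in V$, Hensel's lemma gives $c_v\in\ell^\times$ such that $c_vt^v$ is a square in $F$. The norm from $F$ factors through $F_0(\sqrt{c_vt^v})$, so
$$N_{F/F_0}(F^\times)\subset F_0^{\times2}\cdot\{1,c_vt^v\}.\tag{4}$$

*If $V=0$*, the residue forms are the $\langle1,a^v\rangle$. So $\ell$ contains $k'$, and (3) holds.

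*If $\dim V\ge2$*, apply (4) to two different vectors $v$. All norms from $F$ to $F_0$ are then squares, and (3) holds.

*If $V=\{0,v\}$*, put $c=c_v$. Up to scalars, the residue forms are $\langle1,a^v\rangle$ and the forms $\langle1,a^w\rangle\perp c\langle1,a^{w+v}\rangle$ with $w\notin V$. Hence $a^v$ is a square in $\ell$, and $c$ is a norm from every $\ell(\sqrt{a^w})$. In particular $[k'\ell:\ell]\le4$.

We claim that $c\in\ell^{\times2}N_{k'\ell/\ell}((k'\ell)^\times)$. This is clear if the degree is at most $2$. If it is $4$, choose elements $x,x'$ of norm $c$ in two different quadratic subfields. The conic of elements of norm $c$ has infinitely many points, so we can arrange that $\mathrm{Tr}\,x+\mathrm{Tr}\,x'\neq0$. The claim then follows from the classical identity
$$N_{k'\ell/\ell}(x+x')=c\,(\mathrm{Tr}\,x+\mathrm{Tr}\,x')^2.$$
Thus $N_{\ell/k}(c)\in\mathcal N$, and (3) follows from (4). ∎

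Since $q\in I^3K$, its class comes from $H^1(K,\mathbf{Spin}_{14})$. The split group $\mathbf{Spin}_{14}$ is the derived group of a Levi subgroup of the split group $E_8$, and this Levi subgroup has centre $\mathbb G_m$.

Twisting gives a group $\mathcal G$ of type $E_8$ with a parabolic subgroup whose Levi subgroup $M$ satisfies $M/\mathbb G_m\cong\mathbf{PGO}^+(q)$. As $q$ is anisotropic, $\mathcal G$ has index $E_{8,1}^{91}$. By (T1) and Proposition 6.2, $W(K,\mathcal G)\ne1$. Together with §5.3, this proves **part 1 of Theorem C**.

## 7. The remaining indices

Parts of the next two propositions are known; compare [CP] and [PTW]. We include proofs to make the classification complete.

**Proposition 7.1.** *Let $G$ be simply connected of type $E_7$, with $\alpha_6$ circled in its Tits index. Then $G$ is stably rational.*

*Proof.* Let $M$ be a Levi subgroup of the maximal parabolic subgroup attached to $\alpha_6$. Grade $\mathfrak g$ by the coefficient of $\alpha_6$.

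The piece $\mathfrak g_2$ is the vector representation of the factor of type $D_5$. So the derived group of $M$ is $\mathbf{Spin}(q)\times\mathbf{SL}_1(\mathcal Q)$, where $q\in I^2K$ has dimension $10$ and $\mathcal Q$ is a quaternion algebra. The piece $\mathfrak g_1$ is a $K$-form of the tensor product of a half-spin representation and the $2$-dimensional representation. Hence the Clifford invariant of $q$ is $[\mathcal Q]$.

Such a form $q$ is Witt equivalent to $a\pi\perp b\tau$, where $\tau$ is the norm form of $\mathcal Q$ and $\pi$ is a $3$-fold Pfister form, possibly hyperbolic. For anisotropic $q$ this is [H, Thm. 5.1]. For isotropic $q$ it follows from the classical description of such forms in dimension at most $8$ [Kn, §9].

The root $\alpha_6$ is adjacent to a half-spin node of $D_5$ and to the node of $A_1$. Computing cocharacters as in §5.3 gives
$$M/Z(M)^\circ\cong(\mathbf{SO}(q)\times\mathbf{SL}_1(\mathcal Q))/\boldsymbol\mu_2\cong\widetilde M/\mathbb G_m.$$
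Here $\widetilde M$ is the group of pairs $(g,x)\in\mathbf{GO}^+(q)\times\mathbf{GL}_1(\mathcal Q)$ such that $g$ has multiplier $\mathrm{Nrd}(x)$.

The multiplier map $\widetilde M\to\mathbb G_m$ has the rational kernel $\mathbf{SO}(q)\times\mathbf{SL}_1(\mathcal Q)$. Its image on $F$-points consists of the nonzero values of $\tau_F$ that are similarity factors of $q_F$. These are the common nonzero values of $\tau_F$ and $\pi_F$. Now apply Lemma 2.1 to the rational variety $Y=\{\pi(x)=\tau(y)\ne0\}$. Its fibres over $\mathbb G_m$ are products of two quadrics, and they are rational when they have a point. ∎

**Proposition 7.2.** *Let $G$ be simply connected of type $E_6$, with $\alpha_2$ circled in its Tits index. Then $G(K)/R=1$.*

*Proof.* The Levi subgroup attached to $\alpha_2$ is $M=(\mathbf{SU}(B,\tau)\times\mathbb G_m)/\boldsymbol\mu_2$. Here $B$ has degree $6$ over a quadratic étale algebra, and $\tau$ is a unitary involution. Let $\mu:M\to\mathbb G_m$ send $(g,t)$ to $t^2$.

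The representation $\mathfrak g_1$ is a $K$-form of the third exterior power. So the discriminant algebra of $(B,\tau)$ is split, and the index of $B$ divides $3$.

The kernel $\mathbf{SU}(B,\tau)$ of $\mu$ is $R$-trivial. Indeed, its group of $R$-equivalence classes is a reduced Whitehead group, which vanishes in squarefree index by theorems of Wang and Yanchevskiĭ; see [CM]. It therefore suffices to show that $\mu(M(K))=\mu(RM(K))$.

The right side contains all squares, and an extension of $K$ of odd degree splits $B$. By (T2) we may assume that $B$ is split. Then $\tau$ is adjoint to a hermitian form of rank $6$ and trivial discriminant. Its trace form $q$ has dimension $12$ and lies in $I^3K$. The group $\mu(M(K))$ consists of similarity factors of $q$.

Up to squares, these factors are products of norms from finite extensions $F$ over which $q$ is hyperbolic. For anisotropic $q$ this is the main theorem on quadratic forms in [PTW]. For isotropic $q$ it holds because $q$ is then Witt equivalent to a scalar multiple of a $3$-fold Pfister form. Over each such $F$ the group $\mathbf{SU}(B,\tau)$ is quasi-split, so (T2) finishes the proof. ∎

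**Proof of part 2 of Theorem C.** We go through Tits's tables [Ti]. Isotropic groups of type $G_2$ are split, and type $F_4$ is covered by Theorem A. Types ${}^{3,6}D_4$ and ${}^1E_6$ are among the known cases listed in §1.

In type ${}^2E_6$, every isotropic index except ${}^2E_{6,1}^{29}$ has $\alpha_2$ circled. In type $E_7$, every isotropic index except $E_{7,1}^{78}$ and $E_{7,1}^{66}$ has $\alpha_6$ circled. Propositions 7.1 and 7.2 apply to these, and ${}^2E_{6,1}^{29}$ and $E_{7,1}^{78}$ are listed in §1.

In type $E_8$, the remaining isotropic indices are $E_{8,2}^{78}$, $E_{8,2}^{66}$, $E_{8,4}^{28}$ and the split index. All are listed in §1. ∎
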